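\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{\bf Proposition}[section]
\newtheorem{definition}[proposition]{\bf Definition}
\newtheorem{theorem}[proposition]{\bf Theorem}
\newtheorem{lemma}[proposition]{\bf Lemma}
\newtheorem{theoremintro}{\bf Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{\mathbb{D}}
\def\p{\mathbb{P}}
\def\M{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\un{{\underline n}}
\def\uw{{\underline w}}
\def\eps{\varepsilon}
\def\supp{\textup{supp}}
\def\rat{\textup{Rat}}
\def\Per{\textup{Per}}
\def\Crit{\textup{Crit}}
\def\dist{\textup{dist}}
\def\bif{\textup{bif}}
\def\tr{\textup{tr}}

\title{Higher bifurcation currents and cycles with arbitrary multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

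\begin{document}

\begin{abstract}
We prove that, for every $(w_1,\ldots,w_k)\in\C^k$, the degree $d$ rational maps having $k$ cycles with these multipliers equidistribute towards the bifurcation current $T_\bif^k$ of the moduli space when the periods tend to infinity, in any manner. The multipliers may vary with the periods as long as $|w_i|\leq d^{n_i/2+o(n_i)}$, and this exponent is optimal. The convergence holds in every algebraic family. As a consequence, we count the maps having $2d-2$ neutral cycles of given periods and multipliers.
\end{abstract}

\maketitle

\section{Introduction.}

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree $d\geq2$, and let $L(\lambda)$ be the Lyapunov exponent of the maximal entropy measure of $f_\lambda$. By a theorem of DeMarco \cite{DeMarco}, the \emph{bifurcation current} $T_\bif:=dd^cL$ is supported exactly on the bifurcation locus. Its powers $T_\bif^k$, introduced by Bassanelli and Berteloot \cite{BB1}, detect the parameters where $k$ critical points bifurcate independently. Gauthier \cite[Theorem 1]{G1} described their supports in the moduli space $\M_d$: for any $\theta_1,\ldots,\theta_k\in\R\setminus\Z$, the classes having $k$ distinct cycles of multipliers $e^{2i\pi\theta_1},\ldots,e^{2i\pi\theta_k}$ form a dense subset of $\supp(T_\bif^k)$. His proof does not control the periods. Let $\Per_n(w)$ be the hypersurface of parameters with a cycle of period $n$ and multiplier $w$. The introduction of \cite{G1} raises a stronger question: for fixed multipliers and suitable periods, is $T_\bif^k$ the limit of
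\begin{equation}\label{eq:wedge}
d^{-(n_1+\cdots+n_k)}\,[\Per_{n_1}(w_1)]\wedge\cdots\wedge[\Per_{n_k}(w_k)]\ ?
\end{equation}

\medskip

Here is what was known. For $k=1$, Bassanelli and Berteloot proved the convergence for $|w|<1$ in any family \cite{BB2}, and for $|w|=1$ in the space of polynomials \cite{BB3}. In the latter space, Gauthier \cite{G2} treated every $w\in\C$. Buff and Gauthier \cite{BG} in degree $2$, and recently Okuyama \cite{Ok} in all degrees, allowed the multiplier to grow exponentially. For $k\geq2$, attracting multipliers were treated in maximal codimension by Favre and Gauthier \cite{FG} for polynomials, and by Gauthier, Okuyama and Vigny \cite{GOV} in $\M_d$. The paper \cite{GOV} also proves, in any algebraic family, the convergence after averaging on the multipliers. It deduces the convergence along sparse sequences of periods for multipliers outside an unspecified pluripolar set. To our knowledge, the question was open in $\M_d$ for prescribed multipliers of modulus at least $1$, even for $k=1$.

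We answer it for all multipliers and all periods. Throughout, $\Lambda$ is either $\M_d$ or an irreducible quasi-projective variety parametrizing an algebraic family, and $1\leq k\leq m:=\dim\Lambda$. For $\un=(n_1,\ldots,n_k)$, set $|\un|:=\sum n_i$. Let $X_\un$ be the variety of tuples $(\lambda,\cO_1,\ldots,\cO_k)$, where the $\cO_i$ are distinct cycles of $f_\lambda$ of exact periods $n_i$. When $\Lambda=\M_d$, the tuples are taken up to conjugacy. Let $\pi:X_\un\to\Lambda$ be the projection and $\rho:X_\un\to\C^k$ the multiplier map. For $\uw\in\C^k$, we set
$$Z_\un(\uw):=\sum_V\pi_*[\overline V],$$
where $V$ runs over the irreducible components of $\rho^{-1}(\uw)$ of dimension $m-k$, each counted once. Unlike \eqref{eq:wedge}, this current is always defined, for instance when two pairs $(n_i,w_i)$ coincide. We say that a sequence of pairs $(\un,\uw)$, whose index we omit, has \emph{growth at most} $\chi$ if
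$$\min_in_i\to\infty\quad\text{and}\quad\limsup\ \max_i\frac{\log^+|w_i|}{n_i}\leq\chi .$$
Fixed multipliers correspond to $\chi=0$. Our main result is the following.

\begin{theoremintro}\label{tm:moduli}
Let $1\leq k\leq 2d-2$. Along any sequence $(\un,\uw)$ of growth at most $\frac12\log d$,
$$d^{-|\un|}Z_\un(\uw)\longrightarrow T_\bif^k\quad\text{on }\M_d.$$
If the hypersurfaces $\Per_{n_i}(w_i)$ intersect properly, the currents \eqref{eq:wedge} also converge to $T_\bif^k$. Both assertions become false if $\frac12\log d$ is replaced by any larger number.
\end{theoremintro}

This is a case of a theorem on algebraic families. Denote by $Z_\un^\tr(\uw)$ the part of $Z_\un(\uw)$ along which the defining equations are generically transverse (see Section \ref{sec:per}). Call a family \emph{free of critical relations} if each critical point that is not persistently preperiodic is generically simple, and is not persistently sent to a critical point by a positive iterate. We fix an embedding $\Lambda\subset\p^M$.

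\begin{theoremintro}\label{tm:family}
Let $\chi\geq0$. Assume that $T_\bif^k$ gives no mass to $\{L\leq\chi\}$, which always holds if $\chi<\frac12\log d$. Consider a sequence $(\un,\uw)$ of growth at most $\chi$.
\begin{enumerate}
\item If the hypersurfaces $\Per_{n_i}(w_i)$ intersect properly, the currents \eqref{eq:wedge} converge to $T_\bif^k$ on $\Lambda$.
\item If the $w_i$ are non-zero, or if the family is free of critical relations, then $d^{-|\un|}Z_\un(\uw)$ and $d^{-|\un|}Z^\tr_\un(\uw)$ both converge on $\p^M$ to the extension of $T_\bif^k$ by zero.
\end{enumerate}
Conversely, if $T_\bif^k$ gives mass to $\{L<\chi\}$, both conclusions fail for some sequence with $|w_i|=e^{\chi n_i}$.
\end{theoremintro}

Item (2) says in addition that no mass escapes to infinity and that asymptotically all solutions are transverse. It needs a restriction at $w_i=0$, since $\Per_n(0)$ has multiplicity $d-1$ in the family $z^d+\lambda$.

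Our third result sharpens \cite[Theorem 1]{G1}, and extends the counting and equidistribution of \cite{GOV} from the open unit polydisc to the closed one. Let $\Per_\un(\uw):=\pi(\rho^{-1}(\uw))$, and let $\textup{Stab}(\un,\uw)$ be the group of permutations of the indices that preserve the pairs $(n_i,w_i)$.

\begin{theoremintro}\label{tm:neutral}
In $\M_d$, the following holds.
\begin{enumerate}
\item For any $\uw\in\C^k$, an open set meeting $\supp(T_\bif^k)$ meets $\Per_\un(\uw)$ as soon as $\min_in_i$ is large enough.
\item If $k=2d-2$ and $|w_i|\leq1$ for all $i$, the set $\Per_\un(\uw)$ is finite. As $\min_in_i\to\infty$,
$$\frac{\#\textup{Stab}(\un,\uw)}{d^{|\un|}}\sum_{[f]\in\Per_\un(\uw)}\delta_{[f]}\longrightarrow\mu_\bif:=T_\bif^{2d-2},$$
and the total masses converge to $\mu_\bif(\M_d)$.
\end{enumerate}
\end{theoremintro}

The proof does not try to intersect the limits of the potentials. We construct enough solutions to bound every cluster value from below by $T_\bif^k$, and we conclude by comparing total masses. The cycles are added one at a time, by increasing period. Each step takes place on a curve $S$ cut out by the previous conditions. On $S$, we follow a critical orbit for a time $t$, which is a small fraction of the new period $n$, and we close it up with an inverse branch of $f^{n-t}$. This produces a disc of periodic points on which the multiplier takes all values up to an exponentially large size. The Riemann--Hurwitz formula shows that this construction accounts for almost all the mass, provided the genus of $S$ is not exponentially larger than its degree. The point that makes the induction work is that the ratio of the two is controlled by a polynomial in the periods.

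Several ingredients are borrowed. The count of inverse branches goes back to Lyubich \cite{Lyubich} and Briend--Duval \cite{BD}. Counting islands comes from the theory of laminar currents \cite{BLS}, and was used in parameter spaces by Dujardin \cite{Duj}. The closing step is a quantitative relative of McMullen's construction of small Mandelbrot sets \cite{McM2}, on which \cite{G1} relies. The bound on total masses rests on an estimate of \cite{GOV}. Related results on expansion and transversality at $\mu_\bif$-typical parameters appear in \cite{BH}; we do not use them.

We obtain no speed of convergence, and we do not identify the limit when $T_\bif^k$ gives mass to $\{L\leq\chi\}$. For $k=1$ and polynomials, this limit is known \cite{BG,Ok}.

Section 2 collects preliminaries. Section 3 proves the estimate on curves, and Section 4 deduces the three theorems.

\section{Preliminaries.}

\subsection{The bifurcation currents.}\label{sec:currents}
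We normalize $dd^c\log|z|=\delta_0$, and $\omega$ denotes the Fubini--Study form of any projective space. On $\p^1$ we use the spherical metric, with discs $\D(a,r)$ and derivative $f^\#$. For currents, $R\geq R'$ means that $R-R'$ is weakly positive.

Let $\mu_f$ be the maximal entropy measure of $f$, so that $L(f)=\int\log f^\#\,d\mu_f$. The function $L$ is continuous and plurisubharmonic. Hence $T_\bif^k$ gives no mass to proper subvarieties; if $\Lambda$ is singular, we compute it on the smooth part. One has $L\geq\frac12\log d$, with equality only for Latt\`es maps \cite{Led,Zdunik}. The measures $\mu_f$ have locally uniformly H\"older potentials \cite{DS}. So, for $f$ in a compact subset of $\rat_d$, there are $C>0$ and $0<\alpha\leq1$ such that
\begin{equation}\label{eq:holder}
\mu_f(\D(a,r))\leq Cr^\alpha\quad\text{for all }a\text{ and }r.
\end{equation}

A holomorphic family has a Green current $\widehat T=\omega+dd^cg$ on $\Lambda\times\p^1$, with $g$ locally continuous, whose slices are the measures $\mu_\lambda:=\mu_{f_\lambda}$. For a marked point $a:\Lambda\to\p^1$, let $T_a$ be the pull-back of $\widehat T$ by the graph of $a$. Then $T_{f(a)}=d\,T_a$, so $T_a=0$ if $a$ is persistently preperiodic. If the critical points $c$ are marked, with generic local degrees $e_c$, then $T_\bif=\sum_c(e_c-1)T_c$ (see \cite{DeMarco,DF}).

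\subsection{Prepared families.}
Suppose that the critical points are marked, and consider those that are not persistently preperiodic. Call such a point \emph{terminal} if none of its positive iterates is identically a critical point. Each of them is identically mapped to a unique terminal point, after a number of steps that may be $0$. Let $s$ be the largest of these numbers. A \emph{base point} is a point $\zeta$ such that $f^s(\zeta)$ is terminal. We denote by $e_\zeta\geq2$ the local degree of $f^{s+1}$ at $\zeta$. In a family free of critical relations, $s=0$ and $e_\zeta=2$.

\begin{definition}
An algebraic family is \emph{prepared} if:
\begin{enumerate}
\item $\Lambda$ is closed in some $\C^M$, its closure $\overline\Lambda\subset\p^M$ is smooth, and $f_\lambda$ has a homogeneous lift whose coefficients are affine functions of $\lambda$;
\item the critical points are given by disjoint marked points, and so are the base points, with $e_c$ and $e_\zeta$ constant.
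\end{enumerate}
\end{definition}

For any $\Lambda$, there is an \'etale morphism from a prepared family onto a smooth Zariski open set $\Lambda_0\subset\Lambda$. Indeed, for $\M_d$ start from a subvariety of $\rat_d$ that is generically finite and dominant over $\M_d$, and discard the maps with automorphisms. A finite base change and a restriction give (2). Then choose a smooth projective compactification and a very ample line bundle with a section $\sigma$ vanishing on the boundary, such that the coefficients of a lift become sections after multiplication by $\sigma$. Removing $\{\sigma=0\}$ gives (1).

For $J>s$, let $\Sigma_J\subset\Lambda$ be the set where, for some base point $\zeta$, one of the following holds:
\begin{itemize}
\item $\zeta\in f^j(\Crit f)$ for some $1\leq j\leq J$;
\item $f^j(\zeta)$ is critical for some $s<j\leq J$;
\item $f^j(\zeta)$ is a terminal critical point for some $0\leq j<s$.
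\end{itemize}

\begin{lemma}\label{lm:base}
In a prepared family, $\Sigma_J$ is a proper subvariety and $T_\bif=\sum_\zeta(e_\zeta-1)T_\zeta$.
\end{lemma}

\begin{proof}
The first relation cannot hold identically, by maximality of $s$. The other two cannot either, by definition of terminal points.

Let $c$ be terminal. The ramification divisor of $f^{s+1}$ is the sum, for $0\leq j\leq s$, of the pull-backs by $f^j$ of that of $f$. Taking degrees over $f^{-s}(c)$ at a generic parameter gives
$$\sum_{f^s(\zeta)=c}(e_\zeta-1)=\sum_{j=0}^s\ \sum_{f^{s-j}(c')=c}d^j(e_{c'}-1),$$
where $c'$ runs over critical points. Multiply by $d^{-s}T_c$, and use $T_\zeta=d^{-s}T_c$ and $T_{c'}=d^{j-s}T_c$. Summing over $c$ gives the formula.
\end{proof}

\subsection{The hypersurfaces $\Per_n(w)$.}\label{sec:per}
A rational map has $d_n\sim d^n$ points of formal period $n$, counted with multiplicity. The multiplier polynomial $p_n(\lambda,w)$ is a regular function on $\Lambda\times\C$ with
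$$p_n(\lambda,w)^n=\prod_z\big((f_\lambda^n)'(z)-w\big),$$
the product being taken over these points (see \cite[Chapter 4]{Silverman} and \cite[\S2.4]{GOV}). By definition, $[\Per_n(w)]$ is the divisor of $p_n(\cdot,w)$. For $w\neq1$, its support consists of the parameters having a cycle of exact period $n$ and multiplier $w$. For $R>0$, the function
$$u_{n,R}:=\frac1{d_n}\int_0^{2\pi}\log|p_n(\cdot,Re^{i\theta})|\frac{d\theta}{2\pi}=\frac1{n\,d_n}\sum_z\log\max\{|(f^n)'(z)|,R\}$$
is continuous and plurisubharmonic. Fubini's theorem gives (see \cite{BB2,GOV})
\begin{equation}\label{eq:fubini}
\bigwedge_{j=1}^kdd^cu_{n_j,R_j}=\frac1{\prod_jd_{n_j}}\int_{[0,2\pi]^k}\bigwedge_{j=1}^k[\Per_{n_j}(R_je^{i\theta_j})]\,\frac{d\theta_1\cdots d\theta_k}{(2\pi)^k}.
\end{equation}
We will use the following case of \cite[Theorem 3.1]{GOV}. Here $g_f$ is the Green function of a lift of $f$ whose resultant has modulus $1$.

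\begin{theorem}[Gauthier--Okuyama--Vigny]\label{tm:GOV}
There is $A=A(d)$ such that, for all $f\in\rat_d$ and $n\geq1$,
$$|u_{n,1}(f)-L(f)|\leq A\Big(\log\sup_{\p^1}f^\#+\sup_{\p^1}|g_f|\Big)\,d^{-n}\sum_{j\mid n}j^2.$$
\end{theorem}

Consider a point of $\rho^{-1}(\uw)$ above a smooth point of $\Lambda$, without automorphisms if $\Lambda=\M_d$, and pick $z_i\in\cO_i$. We call this point \emph{transverse} if the $2k$ equations
$$f_\lambda^{n_i}(z_i)=z_i,\qquad(f_\lambda^{n_i})'(z_i)=w_i$$
have independent differentials on $\Lambda\times(\p^1)^k$. The current $Z^\tr_\un(\uw)$ is defined like $Z_\un(\uw)$, using only the components that contain a transverse point.

\begin{lemma}\label{lm:generic}
There are a dense Zariski open set $W_\un\subset(\C^*)^k$ and an integer $\Delta_\un$ such that:
\begin{enumerate}
\item for $\uw\in W_\un$, the $\Per_{n_i}(w_i)$ intersect properly, and their product equals $Z_\un(\uw)$, which has degree $\Delta_\un$;
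\item $\deg Z_\un(\uw)\leq\Delta_\un$ for every $\uw\in\C^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Periodicity is given by one equation per cycle and $\pi$ has finite fibres, so $X_\un$ has pure dimension $m$. For generic $\uw$, the $w_i$ are distinct and different from $1$. Moreover $\rho^{-1}(\uw)$ is empty or of pure dimension $m-k$, each of its components meets $\pi^{-1}(\Lambda_0)$, and $\rho$ is generically a submersion along it. Locally on $\Lambda_0$, the function $p_{n_i}(\cdot,w_i)$ is a unit times the product of the functions $\rho_\cO-w_i$, where $\rho_\cO$ is the multiplier of the continuation of a cycle $\cO$ of period $n_i$ and multiplier $w_i$. This proves (1), the degree being constant on a Zariski open set.

For any $\uw$, let $H$ be a general linear subspace of codimension $m-k$. Then $\rho^{-1}(\uw)\cap\pi^{-1}(H)$ has at least $\deg Z_\un(\uw)$ isolated points. At each of them $\pi^{-1}(H)$ has dimension at least $k$, so the germ of $\rho|_{\pi^{-1}(H)}$ is finite and surjective. These isolated points therefore persist for $\uw'\in W_\un$ close to $\uw$, where there are at most $\Delta_\un$ of them.
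\end{proof}

\subsection{Two distortion estimates.}
The first one is the length--area inequality of \cite[Appendix]{BD}.

\begin{lemma}[Briend--Duval]\label{lm:area}
If $h$ is a holomorphic map from $\{|z|<2\}$ to $\p^M$, the diameter of $h(\{|z|<1\})$ is at most $C(\int h^*\omega)^{1/2}$, where $C$ depends only on $M$.
\end{lemma}

For $f$ in a compact subset of $\rat_d$, the diameter of $\Crit f$ is bounded from below. A univalent inverse branch of an iterate of $f$ omits $\Crit f$. Koebe's theorem thus gives the following.

\begin{lemma}\label{lm:koebe}
For $f$ in a compact subset of $\rat_d$, any univalent inverse branch $h$ of an iterate of $f$ on a small disc $\D(a,2r)$ satisfies $h^\#(x)\leq C/r$ and $h^\#(x)\leq Ch^\#(x')$ for $x,x'\in\D(a,r)$.
\end{lemma}

\section{Cycles with a prescribed multiplier along a curve.}

In this section the family is prepared. A \emph{curve in $\Lambda$} is a non-constant morphism $p:S\to\Lambda$ from a smooth connected algebraic curve. We pull back functions, currents and marked points to $S$ without changing their names. Let $\overline S$ be the smooth compactification of $S$, and set
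$$\deg S:=\int_Sp^*\omega,\qquad\kappa(S):=2\,\textup{genus}(\overline S)+\#(\overline S\setminus S).$$
Let $\mathcal T_n(S,w)$ be the set of pairs $(y,\cO)$, where $y\in S$ and $\cO$ is a cycle of $f_{p(y)}$ of exact period $n$ and multiplier $w$, at which the equations $f^n(z)=z$ and $(f^n)'(z)=w$ are transverse on $S\times\p^1$. We prove the following estimate, which is uniform in $S$.

\begin{theorem}\label{tm:curve}
Let $\chi\geq0$, let $K\subset\{L>\chi\}$ be compact, and let $\eta>0$. There is $J>s$ with the following property. For any continuous $\varphi:\Lambda\to[0,1]$ with support in $K\setminus\Sigma_J$, there are $\tau>0$ and $n_0$ such that
$$d^{-n}\sum_{(y,\cO)\in\mathcal T_n(S,w)}\varphi(y)\ \geq\ \int_S\varphi\,T_\bif-\eta\big(\deg S+e^{-\tau n}\kappa(S)\big)$$
for every curve $S$ in $\Lambda$, every $n\geq n_0$, and every $w$ with $0<|w|\leq e^{\chi n}$. If the family is free of critical relations, $w=0$ is allowed.
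\end{theorem}

Below, $C$ and $c>0$ denote constants depending only on the family and on $K$. We fix $Q\geq2$ bounding $f_\lambda^\#$ for $\lambda$ in a neighborhood of $K$.

\subsection{Technical lemmas.}
We first select expanding backward orbits at one parameter.

\begin{lemma}\label{lm:backward}
Fix a small $r>0$, an integer $J\geq1$, and $0<\eps\leq\frac1{10}\log d$. Let $f=f_\lambda$ with $\lambda\in K$, and assume that $\D(z_0,2r)$ does not meet $f^j(\Crit f)$ for $1\leq j\leq J$. For $q$ large, there is a set $G\subset f^{-q}(z_0)$ such that:
\begin{enumerate}
\item $(f^j)^\#(f^i(a))\geq e^{jL(f)-\eps q}$ for $a\in G$ and $i,j\geq0$ with $i+j\leq q$;
\item $d^{-q}\sum_{a\in G}\theta(a)\geq\int\theta\,d\mu_f-2d^{1-J}-o(1)$ for any fixed smooth $\theta:\p^1\to[0,1]$;
\item $d^{-q}\#(G\cap\D(x,R))\leq CR^\alpha+O(q^{-2})$ for all $x$ and $R$.
\end{enumerate}
The error terms, as $q\to\infty$, are uniform in $\lambda$, $z_0$, $x$ and $R$.
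\end{lemma}

\begin{proof}
Let $N_j$ be the number of univalent inverse branches of $f^j$ on $\D(z_0,2r)$. Their images are disjoint, so at most $2d-2$ of them contain a critical value. Thus $N_J=d^J$ and $N_{j+1}\geq d(N_j-2d+2)$, which gives $N_q\geq(1-2d^{1-J})d^q$.

Let $\nu$ be the normalized area of $\D(z_0,r)$, and $\nu_j:=d^{-j}(f^j)^*\nu$. We have $\nu-\mu_f=dd^cu$ with $u$ continuous and $|u|\leq C_r$. Hence
\begin{equation}\label{eq:dsh}
|\langle\nu_j-\mu_f,\psi\rangle|\leq C_r\,d^{-j}\,\|dd^c\psi\|
\end{equation}
whenever $\psi$ is a difference of quasi-subharmonic functions. This applies to $\psi_\ell:=(\ell L(f)-\log(f^\ell)^\#)^+$, for which $\|dd^c\psi_\ell\|\leq Cd^\ell$.

Set $I_\ell(f):=\ell^{-1}\int\psi_\ell\,d\mu_f$. Since $\log(f^\ell)^\#$ has mean $\ell L(f)$, we also have $I_\ell(f)=\ell^{-1}\int(\log(f^\ell)^\#-\ell L(f))^+d\mu_f$, so $I_\ell$ is continuous. By subadditivity and Birkhoff's theorem, $I_\ell$ decreases to $0$ along the powers of $2$. By Dini's theorem, the convergence is uniform on $K$.

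Cut $\{0,\ldots,q-1\}$ into blocks of length $\ell$ and at most one shorter block. Let $\Psi$ be the sum of the functions $\psi_{\ell'}\circ f^i$ over the blocks $[i,i+\ell')$. Since $f^i_*\nu_q=\nu_{q-i}$, the estimate \eqref{eq:dsh} gives $\int\Psi\,d\nu_q\leq qI_\ell(f)+C_{\ell,r}$. Letting $\ell$ tend to infinity slowly with $q$, we obtain $\nu_q\{\Psi>\eps q/2\}=o(1)$.

Any interval of times is contained in a union of consecutive blocks that is longer by at most $2\ell$. So, if $\Psi(x)\leq\eps q/2$ and $i+j\leq q$, then
$$(f^j)^\#(f^i(x))\geq Q^{-2\ell}e^{jL(f)-\eps q/2}.$$
Keep the univalent branches $g$ of $f^{-q}$ for which $g(\D(z_0,r))$ contains such a point $x$, and let $G$ be the set of the points $g(z_0)$. Lemma \ref{lm:koebe}, applied to $f^i\circ g$ and $f^{i+j}\circ g$, gives (1).

The corresponding sets $g(\D(z_0,r))$ are disjoint. Each has $\nu_q$-mass $d^{-q}$ and diameter at most $Ce^{-4\eps q}$, and their total mass is at least $1-2d^{1-J}-o(1)$. So (2) follows from \eqref{eq:dsh}. Item (3) follows from \eqref{eq:holder} and \eqref{eq:dsh}, applied to a cut-off function of a disc, whose Laplacian has bounded mass.
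\end{proof}

From now on $\eps>0$ is small, and we set
$$r_n:=e^{-\eps n},\qquad t:=\lceil8\eps n/\log d\rceil,\qquad q:=n-t.$$
Thus $d^t\geq r_n^{-8}$ and $Q^t\leq e^{C\eps n}$ for $n$ large. The next lemma continues the selected orbits to nearby parameters.

\begin{lemma}\label{lm:shadow}
Let $n$ be large, $\lambda_0\in K$, and let $a\in f_{\lambda_0}^{-q}(z_0)$ satisfy item (1) of Lemma \ref{lm:backward}. For $\lambda$ and $z$ within $r_n^{5/2}$ of $\lambda_0$ and $z_0$, there is a holomorphic solution $g_\lambda(z)$ of $f_\lambda^q(g_\lambda(z))=z$ such that, for $0\leq i<q$,
$$\dist\big(f_\lambda^i(g_\lambda(z)),f_{\lambda_0}^i(a)\big)\leq r_n^{5/4},\qquad\frac{f_\lambda^\#(f_\lambda^i(g_\lambda(z)))}{f^\#_{\lambda_0}(f^i_{\lambda_0}(a))}=1+O(n^{-2}).$$
Distinct points $a$ give distinct values of $g_\lambda(z)$.
\end{lemma}

\begin{proof}
Put $a_j:=f_{\lambda_0}^{q-j}(a)$ and $b_j:=f_{\lambda_0}^\#(a_j)$. Every product $b_i\cdots b_j$ with $1\leq i\leq j\leq q$ is at least $r_n$. In charts obtained by rotation, the derivative of $f_\lambda$ on $\D(a_j,r_n^{9/8})$ equals that of $f_{\lambda_0}$ at $a_j$, up to a factor $1+O(r_n^{1/8})$. So $f_\lambda$ is injective on this disc, and a point at distance at most $E_{j-1}$ from $a_{j-1}$ has a preimage at distance at most
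$$E_j:=(1+1/n)\,(E_{j-1}+Cr_n^{5/2})/b_j$$
from $a_j$, provided that $E_j\leq r_n^{9/8}/2$. Starting from $E_0=r_n^{5/2}$, we get $E_j\leq Cn\,r_n^{-1}r_n^{5/2}\leq r_n^{5/4}$. The construction can thus be carried out for all $j\leq q$.

Finally, $f_{\lambda_0}$ is injective on $\D(a_j,cr_n)$. Two distinct backward orbits are therefore at distance at least $cr_n$ at the first step where they differ, and their continuations remain distinct.
\end{proof}

\subsection{Closing a critical orbit.}

\begin{lemma}\label{lm:closing}
Let $\eps$ be small enough in terms of $K$ and $\chi$. Let $J>s$, let $K_0\subset K\setminus\Sigma_J$ be compact, and let $n$ be large. Take a base point $\zeta$, a parameter $\lambda_0\in K_0$, and $a\in f_{\lambda_0}^{-q}(\zeta(\lambda_0))$ satisfying item (1) of Lemma \ref{lm:backward}. Let $u\mapsto\lambda(u)$ be holomorphic on $\D(a,r_n)$, with values within $r_n^3$ of $\lambda_0$. Writing $f=f_{\lambda(u)}$ and $\zeta=\zeta(\lambda(u))$, assume that for all $u$,
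\begin{equation}\label{eq:hyp}
f^t(\zeta)=u\quad\text{and}\quad\dist(u,f^j(\Crit f))\geq r_n\ \text{ for }1\leq j\leq t-J.
\end{equation}
Then, for $w$ as in Theorem \ref{tm:curve}, the system $f^n(z)=z$, $(f^n)'(z)=w$ has $e_\zeta-1$ distinct transverse solutions $(u,z)$ such that:
\begin{enumerate}
\item $\dist(z,\zeta)\leq r_n^3$ and $f^t(z)=g_{\lambda(u)}(z)$, with $g$ given by Lemma \ref{lm:shadow};
\item for $0\leq i<n$, the point $f^i(z)$ lies within $Q^{-t}r_n/4$ of a terminal critical point if and only if $i=s$.
\end{enumerate}
In particular $z$ has exact period $n$, and its cycle determines $z$ and $\zeta$.
\end{lemma}

\begin{proof}
Use charts obtained by rotation, centered at $\zeta(\lambda_0)$ in the source and at $a$ in the target. Write $e:=e_\zeta$, $z=\zeta+v$, and
$$F(u,v):=f^t(z)=u+v^eA(u,v),\qquad G(u,v):=g_{\lambda(u)}(z).$$
We have $|F|<1$ for $|v|<2cQ^{-t}$. By Cauchy's estimates, $|A|\leq CQ^{te}$ and $|\partial_vA|\leq CQ^{t(e+1)}$ for $|v|<cQ^{-t}$.

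By \eqref{eq:hyp}, the inverse branch of $f^{t-J}$ sending $u$ to $f^J(\zeta)$ is univalent on $\D(u,r_n)$. Lemma \ref{lm:koebe} gives $(f^{t-J})^\#(f^J(\zeta))\geq cr_n$. Near $K_0$, the map $f^J$ has local degree exactly $e$ at $\zeta$, and its leading coefficient there is bounded from below. So $|A(u,0)|\geq c_0r_n$, where $c_0>0$ depends on $K_0$ and $J$.

Set $\sigma:=(Q^{-t}r_n)^{e+4}$, so that $\sigma\geq e^{-C\eps n}$. For $|v|\leq\sigma$ and $n$ large, the above bounds and Lemma \ref{lm:shadow} give
$$|F-u|\leq\frac{r_n}{10},\qquad|G|\leq\frac{r_n}{10},\qquad\partial_vF=v^{e-1}A_1\quad\text{with}\quad r_n^2\leq|A_1|\leq e^{C\eps n}.$$
By Rouch\'e's theorem, the equation $F=G$ has a unique root $u(v)$ with $|u|<r_n/2$. This root is simple, hence holomorphic in $v$. Near it, the equation $F=G$ is equivalent to $f^n(z)=z$. We have thus found a smooth disc of periodic points, parametrized by $v$, with multiplier
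$$\rho(v)=\frac{\partial_vF}{\partial_vG}(u(v),v)=v^{e-1}U(v).$$
Since $cQ^{-q}\leq|\partial_vG|\leq Ce^{-qL(\lambda_0)+\eps q}$, the function $U$ is holomorphic on $\{|v|<\sigma\}$ and
$$e^{nL(\lambda_0)-C\eps n}\leq|U|\leq e^{Cn}.$$
If $\eps$ is small compared to $\min_KL-\chi$, we get $|U|\geq1$ and $|w/U|<(\sigma/n^2)^{e-1}$. By Rouch\'e's theorem again, $v^{e-1}=w/U(v)$ has $e-1$ roots in $\{|v|<\sigma/n^2\}$. The harmonic function $\log|U|$ takes values in $[0,Cn]$, so $|vU'/U|\leq C/n$ at these roots. Therefore
$$\rho'(v)=v^{e-2}U(v)\big(e-1+vU'(v)/U(v)\big)\neq0,$$
because $v\neq0$ if $w\neq0$, and $e=2$ if $w=0$. The roots are simple, which gives the transverse solutions and (1).

It remains to check (2). For $i<t$, the point $f^i(z)$ is within $CQ^t\sigma\leq Q^{-t}r_n/10$ of $f^i(\zeta)$. The point $f^s(\zeta)$ is terminal. For $i<J$ with $i\neq s$, the distance from $f^i(\zeta)$ to the terminal points is bounded from below, since $K_0\cap\Sigma_J=\emptyset$. For $J\leq i<t$, the hypothesis \eqref{eq:hyp} gives $\dist(f^i(\zeta),\Crit f)\geq Q^{-t}r_n$. For $t\leq i<n$, Lemma \ref{lm:shadow} gives $f^\#(f^i(z))\geq r_n/2$, so $\dist(f^i(z),\Crit f)\geq cr_n$. This proves (2). The cycle then determines $z$, and $\zeta$ is the base point closest to $z$.
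\end{proof}

\subsection{Counting islands: proof of Theorem \ref{tm:curve}.}
It is enough to prove the inequality with $C\eta$ in place of $\eta$. Fix $\eps$ as in Lemmas \ref{lm:backward} and \ref{lm:closing}. By \eqref{eq:holder}, we can cover $\p^1$ by a family $\mathcal D$ of small discs $B$ with $\mu_\lambda(B)\leq\eta$ for $\lambda\in K$, such that the concentric discs $4B$ overlap at most $C$ times. Let $b:=\#\mathcal D$. Let $(\theta_B)$ be a smooth partition of unity subordinate to $\mathcal D$, and let $\sigma_B$ be a smooth probability measure supported in $B$. We choose $J>s$ such that
$$b\,d^{-\alpha J/4}\leq\eta.$$
Now fix $\varphi$, and set $\psi_B(\lambda):=\varphi(\lambda)\int\theta_B\,d\mu_\lambda$. These functions are continuous, with $0\leq\psi_B\leq\eta$ and $\sum_B\psi_B=\varphi$. All the terms $o(\cdot)$ below are uniform in $S$ and $w$. We write $D:=\deg S$ and $\kappa:=\kappa(S)$.

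Fix a base point $\zeta$ and consider $x:=f^t(\zeta):\overline S\to\p^1$. As the lift of $f$ has affine coefficients, the $j$-th iterate of a critical point or of a base point has degree at most $Cd^jD$ on $\overline S$. In particular $\deg x\leq Cd^tD$.

\medskip

\emph{Step 1: the distribution of $x$.} On $\Lambda\times\p^1$, we have $\sigma_B-\widehat T=dd^ch$ with $h$ continuous. Hence $x^*\sigma_B-d^tT_\zeta=dd^c(h(p,x))$ on $p^{-1}(\Lambda)\subset\overline S$. Against a smooth function with compact support in $\Lambda$, this measure has integral $O(D)$. Over a compact subset of $\Lambda$, both $x^*\sigma_B$ and $d^tT_\zeta$ have mass $O(d^tD)$, the latter by the Chern--Levine--Nirenberg inequality. Approximating $\psi_B$ uniformly by smooth functions, we get
\begin{equation}\label{eq:fmt}
\sum_B\int_S\psi_B\,x^*\sigma_B=d^t\int_S\varphi\,T_\zeta+o(d^tD).
\end{equation}

\medskip

\emph{Step 2: good islands.} An \emph{island} over $B$ is a component $\Omega$ of $x^{-1}(4B)$ that is contained in $S$ and mapped bijectively onto $4B$. If $x$ is constant there are none, and the left-hand side of \eqref{eq:fmt} vanishes. Otherwise, a component of degree $\delta\geq2$ contains at least $\delta-1\geq\delta/2$ critical points of $x$, counted with multiplicity. By the Riemann--Hurwitz formula, $x$ has at most $2\deg x+\kappa$ critical points. So the degrees of the components that are not islands, summed over all $B$, add up to at most $C(d^tD+\kappa)$. These components contribute at most $C\eta(d^tD+\kappa)$ to \eqref{eq:fmt}.

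Call an island $\Omega$ \emph{good} if
$$\int_\Omega p^*\omega\leq r_n^7\quad\text{and}\quad\int_\Omega(f^j(c'))^*\omega\leq d^{-(t-j)/2}$$
for every critical point $c'$ and every $1\leq j\leq t-J$. The islands over $B$ are disjoint, so the number of those that are not good is at most
$$r_n^{-7}D+C\sum_{j\leq t-J}d^{j+(t-j)/2}D\leq(r_n+Cd^{-J/2})\,d^tD.$$
In total, they contribute at most $C\eta d^tD$ to \eqref{eq:fmt}.

Let $\Omega$ be good. Put $\Omega':=\Omega\cap x^{-1}(2B)$, and let $\lambda_\Omega\in p(\Omega)$ correspond to the center of $B$. By Lemma \ref{lm:area}, for $n$ large,
\begin{equation}\label{eq:diam}
\textup{diam}\,p(\Omega')\leq r_n^3,\qquad\textup{diam}\,f^j(c')(\Omega')\leq C_1d^{-(t-j)/4},
\end{equation}
with $C_1$ an absolute constant. There are at most $Cb\,d^tD$ islands, and each has mass $1$ for $x^*\sigma_B$. By uniform continuity of $\psi_B$, we deduce from \eqref{eq:fmt} that
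\begin{equation}\label{eq:islands}
\sum_B\sum_{\Omega\text{ good}}\psi_B(\lambda_\Omega)\geq d^t\int_S\varphi\,T_\zeta-C\eta(d^tD+\kappa).
\end{equation}

\medskip

\emph{Step 3: backward orbits.} Choose $r>0$ such that, on $\supp(\varphi)$, the disc $\D(\zeta,2r)$ avoids $f^j(\Crit f)$ for $1\leq j\leq J$. Let $\Omega$ be a good island over $B$ with $\varphi(\lambda_\Omega)>0$. Apply Lemma \ref{lm:backward} to $f_{\lambda_\Omega}$ and $\zeta(\lambda_\Omega)$. From the resulting set $G$, remove the points outside $B$. Remove also the points within $C_1d^{-(t-j)/4}+2r_n$ of $f_{\lambda_\Omega}^j(\Crit f_{\lambda_\Omega})$, for each $1\leq j\leq t-J$. Call $G_\Omega$ what remains. By item (3) of the lemma, the second removal concerns at most $(Cd^{-\alpha J/4}+o(1))d^q$ points. Item (2) then gives
$$d^{-q}\sum_{a\in G_\Omega}\theta_B(a)\geq\int\theta_B\,d\mu_{\lambda_\Omega}-C\eta/b.$$
Together with \eqref{eq:islands}, this yields
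\begin{equation}\label{eq:triples}
\sum_{(B,\Omega,a)}\varphi(\lambda_\Omega)\,\theta_B(a)\geq d^n\int_S\varphi\,T_\zeta-C\eta(d^nD+d^q\kappa).
\end{equation}

\medskip

\emph{Step 4: conclusion.} Let $a\in G_\Omega$. By \eqref{eq:diam}, the map $\lambda:=p\circ(x|_\Omega)^{-1}$ on $\D(a,r_n)$ satisfies the hypotheses of Lemma \ref{lm:closing}. So $(\zeta,B,\Omega,a)$ gives $e_\zeta-1$ elements $(y,\cO)$ of $\mathcal T_n(S,w)$, with $y\in\Omega'$ and
$$\varphi(y)\,\theta_B(x(y))=\varphi(\lambda_\Omega)\,\theta_B(a)+o(1).$$
There are $O(d^nD)$ such quadruples, so these errors add up to $o(d^nD)$.

A pair $(y,\cO)$ obtained in this way determines $z$ and $\zeta$, by Lemma \ref{lm:closing}. Once $B$ is given, it also determines the island $\Omega\ni y$, and then $a$, by the last assertion of Lemma \ref{lm:shadow}. Since $\sum_B\theta_B(x(y))=1$, we obtain
$$\sum_{(y,\cO)\in\mathcal T_n(S,w)}\varphi(y)\geq\sum_\zeta(e_\zeta-1)\sum_{(B,\Omega,a)}\varphi(\lambda_\Omega)\,\theta_B(a)-o(d^nD).$$
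The theorem now follows from \eqref{eq:triples} and Lemma \ref{lm:base}, with $\tau=8\eps$. \qed

\section{Higher bifurcation currents and prescribed multipliers.}

\subsection{Mass and genus estimates.}
We denote by $\|R\|:=\int R\wedge\omega^{m-k}$ the mass of a positive $(k,k)$-current on $\Lambda\subset\p^M$.

\begin{lemma}\label{lm:mass}
The mass $\|T_\bif^k\|$ is finite, and $\Delta_\un\leq(\|T_\bif^k\|+o(1))\,d^{|\un|}$ as $\min_in_i\to\infty$.
\end{lemma}

\begin{proof}
The unit torus meets the complement of $W_\un$ in a null set. By \eqref{eq:fubini} and Lemma \ref{lm:generic}, we have $\Delta_\un=\big(\prod_id_{n_i}\big)\,\|\bigwedge_idd^cu_{n_i,1}\|$. The currents involved give no mass to proper subvarieties, so we may compute on a prepared family $\Lambda'$ over $\Lambda_0$. Let $\beta$ be the pull-back of $\omega^{m-k}$ to $\Lambda'$, and set $\Phi:=1+\log(1+|\lambda|^2)$ on $\Lambda'$.

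The resultant of the lift is a nowhere vanishing regular function, so the logarithm of its modulus is $O(\Phi)$. It follows that $\log\sup f_\lambda^\#$, $\sup|g_{f_\lambda}|$ and $L$ are $O(\Phi)$. Given $\eps>0$, Theorem \ref{tm:GOV} then yields $u_{n,1}\leq L+\eps\Phi$ for $n$ large.

We use a classical comparison. Let $u\leq v$ be continuous plurisubharmonic functions on $\Lambda'$, with $v\to+\infty$ at infinity. Then $\int dd^cu\wedge R\leq\int dd^cv\wedge R$ for any closed positive current $R$ of bidimension $(1,1)$. Indeed, for $\delta>0$ and $A$ large, $\max\{u+A,(1+\delta)v\}$ equals $u+A$ on a given compact set and $(1+\delta)v$ near infinity, and Stokes' theorem applies.

Replacing one factor at a time, we see that all the integrals $\int T_\bif^j\wedge(dd^c\Phi)^{k-j}\wedge\beta$ are finite, and that
$$\int\bigwedge_idd^cu_{n_i,1}\wedge\beta\leq\int(T_\bif+\eps\,dd^c\Phi)^k\wedge\beta=\int T_\bif^k\wedge\beta+O(\eps).\qedhere$$
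\end{proof}

Consider now a prepared family of dimension $k\geq2$, periods $n_1,\ldots,n_{k-1}\geq2$ with sum $N$, and multipliers $w_1,\ldots,w_{k-1}$. Let $\Gamma\subset\Lambda\times(\p^1)^{k-1}$ be the set of transverse solutions $(\lambda,z_1,\ldots,z_{k-1})$ of these $k-1$ conditions, the cycles being distinct and of the exact periods. It is a smooth curve.

\begin{lemma}\label{lm:genus}
One can remove finitely many points from $\Gamma$ so that the components $S$ of what remains satisfy $\sum_S\kappa(S)\leq CN^{2k}d^N$, where $C$ depends only on the family.
\end{lemma}

\begin{proof}
Recording all the points of the cycles embeds $\Gamma$ in the smooth projective variety $Y:=\overline\Lambda\times(\p^1)^N$. Denote by $y_j$ the $N$ new coordinates, and by $j^+$ the successor of $j$ in its cycle. After conjugating the family by a constant M\"obius map, we may assume that no $y_j$ is identically $\infty$ on a component of $\Gamma$. We remove from $\Gamma$ the points where some $y_j$ is $\infty$.

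Let $H$ and $h_j$ be the hyperplane classes of the factors of $Y$, and write $f=P_1/P_2$. Near the remaining points, $\Gamma$ is cut out transversely by $N+k-1$ sections $s_l$ of globally generated line bundles $\mathcal L_l$:
\begin{itemize}
\item the $N$ equations $f(y_j)=y_{j^+}$, of class $H+d\,h_j+h_{j^+}$;
\item for each cycle, the equation $\prod_j(P_1'P_2-P_1P_2')(y_j)=w_i\prod_jP_2(y_j)^2$, of class $2n_iH+2d\sum_jh_j$, where $j$ runs over the cycle.
\end{itemize}
Put $E:=N(H+\sum_{j=1}^Nh_j)$. For $C$ large, $CE-K_Y-\sum_l\mathcal L_l$ is nef.

\smallskip

\emph{Adjunction.} Let $S$ be a component. In local trivializations, the form $\bigwedge_lds_l$ corresponds, by contraction with a volume form, to a holomorphic vector field $\xi$ on $Y$ that is tangent to $S$. Let $\gamma(\tau)$ be a local branch of $\overline S$ in $Y$, and write $\xi\circ\gamma=a\gamma'$ with $a$ meromorphic. If $\xi(\gamma(0))\neq0$, the branch is smooth and $a$ is holomorphic. If $\xi(\gamma(0))=0$, then $\xi\circ\gamma$ vanishes at least to the order of $\gamma-\gamma(0)$, so $a$ is holomorphic and $a(0)=0$.

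Thus $\xi$ defines a non-zero holomorphic section of $T\overline S\otimes K_Y\otimes\bigotimes_l\mathcal L_l$, which vanishes wherever the $ds_l$ are dependent. The number of these points plus $2\,\textup{genus}(\overline S)-2$ is therefore at most $CE\cdot\overline S$. Any other point of $\overline S\setminus S$ lies over $\overline\Lambda\setminus\Lambda$, or satisfies $y_j=\infty$, or $y_j=y_{j'}$ for some $j\neq j'$. There are at most $CE\cdot\overline S$ such points. Hence $\kappa(S)\leq CE\cdot\overline S$.

\smallskip

\emph{B\'ezout.} A general divisor in $|E|$ cuts the curves $S$ in $\sum_SE\cdot\overline S$ transverse points, which persist when the sections are perturbed. So $\sum_SE\cdot\overline S\leq E\cdot\prod_l\mathcal L_l$. Each of the $k-1$ multiplier classes is bounded by $2dE$, and $E^k$ is a sum of $O(N^{2k})$ monomials in $H$ and the $h_j$. It remains to see that each such monomial has intersection $O(d^N)$ with $\prod_j(H+d\,h_j+h_{j^+})$.

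Recall that $h_j^2=0$. Consider one cycle, of length $n_i$, and let $I$ be the set of its indices $j$ for which $h_j$ occurs in the monomial. The $n_i$ factors attached to this cycle must supply each $h_j$ with $j\notin I$ exactly once, and $H$ otherwise. If $I=\emptyset$, the coefficient is $d^{n_i}+1$. If not, $I$ cuts the cycle into arcs. On an arc of length $\ell$, exactly one factor supplies $H$; the factors before it supply $h_{j^+}$, and those after it supply $d\,h_j$. The arc contributes $1+d+\cdots+d^{\ell-1}\leq d^\ell$, so the coefficient is at most $d^{n_i}$. The intersection number is thus at most $2^{k-1}d^N\deg\overline\Lambda$.
\end{proof}

\subsection{In an algebraic family: proof of Theorem \ref{tm:family}.}
By Lemmas \ref{lm:generic} and \ref{lm:mass}, the currents $d^{-|\un|}Z_\un(\uw)$ have bounded mass. The main step is the following lower bound.

\begin{proposition}\label{prop:lower}
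Let $(\un,\uw)$ have growth at most $\chi$. Assume that the $w_i$ are non-zero or that the family is free of critical relations. Then any cluster value $R$ of $d^{-|\un|}Z_\un^\tr(\uw)$ satisfies $R\geq T_\bif^k$ on $\{L>\chi\}$.
\end{proposition}

\begin{proof}
We argue by induction on $k$, for all families at once. For $k=0$, with $Z^\tr:=[\Lambda]$, there is nothing to prove. The statement is local, and $T_\bif^k$ gives no mass to $\Lambda\setminus\Lambda_0$. So we may assume that the family is prepared.

\smallskip

\emph{The case $m=k$.} After reordering and extracting, we may assume that $n_k$ is the largest period and that the sequence converges to $R$. Put $\un':=(n_1,\ldots,n_{k-1})$, $\uw':=(w_1,\ldots,w_{k-1})$ and $N:=|\un'|$. We may also assume that $d^{-N}Z^\tr_{\un'}(\uw')$ converges to a current $R'$. By induction, $R'\geq T_\bif^{k-1}$ on $\{L>\chi\}$, so $T_\bif\wedge R'\geq T_\bif^k$ there.

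Let $\varphi:\Lambda\to[0,1]$ be continuous with compact support $K\subset\{L>\chi\}$. Choose $\chi'$ with $\chi<\chi'<\min_KL$, and $\eta>0$. Let $J$ be given by Theorem \ref{tm:curve} for $\chi'$, $K$ and $\eta$. Since $T_\bif^k(\Sigma_J)=0$, there is a continuous function $0\leq\varphi'\leq\varphi$ with support in $K\setminus\Sigma_J$ such that $\langle T_\bif^k,\varphi-\varphi'\rangle\leq\eta$.

Apply Theorem \ref{tm:curve} to $\varphi'$, $n_k$, $w_k$ and the curves $S$ of Lemma \ref{lm:genus}; when $k=1$, take $S=\Lambda$. With $P:=n_1\cdots n_{k-1}$, we have $\sum_Sp_*[\overline S]=P\,Z^\tr_{\un'}(\uw')$. Lemmas \ref{lm:generic}, \ref{lm:mass} and \ref{lm:genus}, together with $N\leq kn_k$, give
$$\sum_S\deg S\leq CPd^N,\qquad e^{-\tau n_k}\sum_S\kappa(S)=o(d^N).$$

Let $(y,\cO)\in\mathcal T_{n_k}(S,w_k)$. The cycle $\cO$ differs from the $k-1$ cycles marked by $y$, because their multipliers are constant on $S$. The first $2k-2$ equations cut out $S$ transversely, so all $2k$ equations are transverse. Thus $(y,\cO)$ defines a transverse point of $\rho^{-1}(\uw)$, and each such point arises at most $P$ times. Dividing by $Pd^N$, we get
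$$\langle d^{-|\un|}Z_\un^\tr(\uw),\varphi\rangle\geq\langle T_\bif\wedge d^{-N}Z^\tr_{\un'}(\uw'),\varphi'\rangle-C\eta-o(1).$$
As $L$ is continuous, we can pass to the limit:
$$\langle R,\varphi\rangle\geq\langle T_\bif\wedge R',\varphi'\rangle-C\eta\geq\langle T_\bif^k,\varphi\rangle-(C+1)\eta.$$
Here $C$ does not depend on $\eta$, so $R\geq T_\bif^k$ on $\{L>\chi\}$.

\smallskip

\emph{The case $m>k$.} It suffices to test against the forms $\varphi\,\ell^*\beta$, where $\varphi\geq0$ has compact support in $\{L>\chi\}$, the map $\ell:\C^M\to\C^{m-k}$ is linear, and $\beta$ is the Euclidean volume form. We may assume that $\ell|_\Lambda$ is dominant.

For almost every $y$, the fibre $\Lambda_y:=\Lambda\cap\ell^{-1}(y)$ is smooth of dimension $k$. If $\Lambda$ is free of critical relations, so are the components of almost every $\Lambda_y$, since only countably many proper subvarieties have to be avoided. A point that is transverse for $\Lambda_y$ is transverse for $\Lambda$. Hence
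$$\langle Z^\tr_\un(\uw),\varphi\,\ell^*\beta\rangle\geq\int\langle Z^\tr_{\un,\Lambda_y}(\uw),\varphi\rangle\,\beta(y).$$
By the previous case, Fatou's lemma and the slicing formula,
$$\langle R,\varphi\,\ell^*\beta\rangle\geq\int\langle(dd^cL|_{\Lambda_y})^k,\varphi\rangle\,\beta(y)=\langle T_\bif^k,\varphi\,\ell^*\beta\rangle.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:family}]
We begin with (2). Along a subsequence, let $R$ and $R^\tr$ be the limits on $\p^M$ of $d^{-|\un|}Z_\un(\uw)$ and $d^{-|\un|}Z_\un^\tr(\uw)$. Since $T_\bif^k$ is carried by $\{L>\chi\}$, Proposition \ref{prop:lower} gives $R\geq R^\tr\geq T_\bif^k$. On the other hand, $\|R\|\leq\|T_\bif^k\|$ by Lemmas \ref{lm:generic} and \ref{lm:mass}. A positive current of zero mass vanishes, so $R=R^\tr=T_\bif^k$.

For (1), recall that a proper intersection of Cartier divisors depends continuously on their equations. So $\bigwedge_i[\Per_{n_i}(w_i)]$ is the limit on $\Lambda$ of $Z_\un(\uw')$ as $\uw'\to\uw$ in $W_\un$. Fix a test form. For each term of the sequence, choose $\uw'\in W_\un$ with $|\uw'-\uw|\leq1$, so close to $\uw$ that the values of these two currents on the form differ by at most $1$. The sequence $(\un,\uw')$ has growth at most $\chi$ and non-zero multipliers. Applying (2) to it proves (1).

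Finally, assume that $T_\bif^k$ gives mass to $\{L<\chi\}$. Set $v_n:=u_{n,e^{\chi n}}-\chi\geq0$ and $h_\ell:=(\ell^{-1}\log(f^\ell)^\#-\chi)^+$, which is a continuous function on $\p^1$. By convexity,
$$v_n(f)\leq d_n^{-1}\sum_{f^n(z)=z}h_\ell(z).$$
Periodic points equidistribute towards $\mu_f$ \cite{Lyubich}, so $\limsup_nv_n(f)\leq\int h_\ell\,d\mu_f$. By Birkhoff's theorem, the last integral tends to $(L(f)-\chi)^+$ as $\ell\to\infty$.

The $v_n$ are plurisubharmonic and locally uniformly bounded, and they tend to $0$ pointwise on $\{L<\chi\}$. By Hartogs' lemma, the convergence is locally uniform on $\Lambda_0\cap\{L<\chi\}$. Hence $\bigwedge_idd^cv_{n_i}\to0$ on this set. Choose $\varphi\geq0$ with compact support in it, such that $\langle T_\bif^k,\varphi\,\omega^{m-k}\rangle>0$. By \eqref{eq:fubini}, we can find $\uw\in W_\un$ with $|w_i|=e^{\chi n_i}$ and $\langle Z_\un(\uw),\varphi\,\omega^{m-k}\rangle=o(d^{|\un|})$. Both (1) and (2) fail along this sequence.
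\end{proof}

\subsection{In the moduli space $\M_d$.}

\begin{proof}[Proof of Theorem \ref{tm:moduli}]
A very general rational map has simple critical points and no critical orbit relation, so $\M_d$ is free of critical relations. The set $\{L\leq\frac12\log d\}$ consists of Latt\`es maps. These are postcritically finite, so they lie in a countable union of proper subvarieties, to which $T_\bif^k$ gives no mass. Theorem \ref{tm:family} thus applies with $\chi=\frac12\log d$.

Multiplication by $i\sqrt d$ on $\C/(\Z+i\sqrt d\,\Z)$ induces a rigid Latt\`es map of degree $d$. By \cite{BB1}, its class belongs to $\supp(\mu_\bif)\subset\supp(T_\bif^k)$. So $T_\bif^k$ gives mass to $\{L<\chi\}$ for every $\chi>\frac12\log d$, and the last assertion of Theorem \ref{tm:family} gives the optimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:neutral}]
Item (1) follows from Theorem \ref{tm:moduli}, since $Z_\un(\uw)$ is supported in the closure of $\Per_\un(\uw)$.

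For (2), the Fatou--Shishikura inequality \cite{Shishikura} shows that the $2d-2$ marked cycles are the only non-repelling ones. We argue as in \cite[\S4.1]{G1}. A curve in $\rho^{-1}(\uw)$ would give a stable algebraic family that is not isotrivial. By McMullen's theorem \cite{McM1}, it would consist of Latt\`es maps, whose cycles are all repelling. So $\rho^{-1}(\uw)$ is finite.

It also follows that the mass of $Z_\un(\uw)$ at $[f]\in\Per_\un(\uw)$ lies between $1$ and $\#\textup{Stab}(\un,\uw)$, and equals the latter number if $f$ has no automorphism. By Theorem \ref{tm:family}, the measures $d^{-|\un|}Z_\un(\uw)$ converge to $\mu_\bif$ on a projective compactification of $\M_d$. The closure of the locus of maps with automorphisms is a proper subvariety. It has zero $\mu_\bif$-measure, so its contribution tends to $0$. This proves (2).
\end{proof}

\begin{remark}
The family of monic centered polynomials of degree $d$ is free of critical relations, because $\infty$ is persistently fixed. On this family $L\geq\log d$. Theorem \ref{tm:family} therefore applies for every $1\leq k\leq d-1$ and every $\chi<\log d$. The threshold cannot exceed $\log d$, since $L=\log d$ on the support of the bifurcation measure \cite{DF}.
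\end{remark}

\end{document}
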